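# Slightly supercritical percolation under the triangle condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the triangle condition implies the mean-field values $\gamma'=1$ and $\Delta'=2$ of the supercritical exponents on every infinite transitive graph. On $\mathbb Z^d$ in high dimensions we also prove $\nu'=1/2$. On finite transitive graphs we show that the triangle condition alone forces a giant component of order $\varepsilon V$ immediately above the scaling window, answering a question of Borgs, Chayes, van der Hofstad, Slade and Spencer. We also determine the order of the second largest component on the hypercube. The main tool is an exponential moment bound for the capacity of a finite supercritical cluster.

## 1. Introduction

Let $G$ be a connected, locally finite, transitive graph of degree $\Omega$ with a root $o$. If $G$ is infinite, $p_c$ is its critical probability for bond percolation. If $G$ has $V<\infty$ vertices, we fix $\lambda>0$ and follow [BCHSS1]: $p_c$ is the parameter at which the expected cluster size is $\lambda V^{1/3}$.

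Write $\mathbb P_s,\mathbb E_s$ for percolation with parameter $p_s=p_c(1+s)$. Let $K(x)$ be the cluster of $x$, and put
$$K=K(o),\qquad T_s(x,y)=\mathbb P_s(x\leftrightarrow y),\qquad T=T_0,\qquad \chi_s=\mathbb E_s|K|.$$

For infinite $G$, the **triangle condition** is $T^3(o,o)<\infty$. For finite $G$ it is the hypothesis of [BCHSS1]: $T^3(x,y)\le\delta_{x,y}+b_0$ and $\lambda V^{1/3}\ge 1/b_0$, where $b_0$ is the small absolute constant of that paper.

By **high-dimensional $\mathbb Z^d$** we mean the nearest-neighbour or a spread-out lattice with $d>6$ and $T(0,x)\asymp(1+\|x\|)^{2-d}$. This implies the triangle condition. It holds for the nearest-neighbour lattice with $d\ge11$ and for sufficiently spread-out lattices with $d>6$ [HHS, Ha, FH]. For small $\lambda$, the finite triangle condition holds on hypercubes and high-dimensional tori [BCHSS2].

### Previous results

The triangle condition gives the exponents $\gamma=\beta=1$ and $\delta=2$ [AN, BA]. On high-dimensional $\mathbb Z^d$, the critical and slightly subcritical radius distributions are also known [KN2, HMS, CHS].

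Much less is known about finite clusters just above $p_c$. Their tails at fixed $p>p_c$ are controlled by [GM] and, on all transitive graphs, by [DERST], but without sharp dependence on $p-p_c$. Hutchcroft [H1] proved $\gamma'=1$ and $\Delta'=2$ under the condition $p_c<p_{2\to2}$, which fails on every amenable graph. Gu, Hutchcroft and Li [GHL] recently computed the diffusivity, time-constant and slab exponents in high dimensions. They note that the quantitative theory of large finite clusters remains open.

On finite graphs, let $\mathcal C_1,\mathcal C_2$ be the two largest clusters. Above the window, [BCHSS1] proves $\mathbb E_\varepsilon|\mathcal C_1|=O(\varepsilon V)$ and $\chi_\varepsilon=O(\varepsilon^2V)$. It asks whether $|\mathcal C_1|=o(\varepsilon V)$ is possible under the triangle condition. Van der Hofstad and Nachmias [HN] proved $|\mathcal C_1|\sim2\varepsilon V$ and $|\mathcal C_2|=o(\varepsilon V)$ on the hypercube, and on other graphs of diverging degree under random walk conditions. They left open the tori of fixed dimension, and the order of $|\mathcal C_2|$ on the hypercube.

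### New results

The positive constants $c,C,\varepsilon_0$ depend on $G$ when $G$ is infinite, and only on $\lambda$ when $G$ is finite. Throughout, $0<\varepsilon\le\varepsilon_0$. For finite $G$ put $\Lambda=\varepsilon V^{1/3}$.

**Theorem A.** *Let $G$ be infinite and satisfy the triangle condition. For all $n\ge1$,*
$$cn^{-1/2}e^{-C\varepsilon^2n}\le\mathbb P_\varepsilon(n\le|K|<\infty)\le Cn^{-1/2}e^{-c(\varepsilon^2n)^{2/5}}.$$
*Hence $\mathbb E_\varepsilon[|K|^k;|K|<\infty]\asymp_k\varepsilon^{1-2k}$ for every $k\ge1$. That is, $\gamma'=1$ and $\Delta'=2$.*

**Theorem B.** *On high-dimensional $\mathbb Z^d$, let $\operatorname{Rad}=\sup_{x\in K}\|x\|_\infty$. For all $R\ge1$,*
$$cR^{-2}e^{-C\sqrt\varepsilon R}\le\mathbb P_\varepsilon(R\le\operatorname{Rad}<\infty)\le CR^{-2}e^{-c\sqrt\varepsilon R}.$$
*In particular $\nu'=1/2$. Moreover, for $n\le\varepsilon^{-(d-2)/2}$ the exponent $2/5$ in Theorem A can be replaced by $1$.*

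**Theorem C.** *Let $G$ be finite and satisfy the triangle condition, and let $\Lambda\ge1$. Then*
$$\mathbb E_\varepsilon|\mathcal C_1|\asymp\varepsilon V,\qquad\chi_\varepsilon\asymp\varepsilon^2V.$$
*For $1\le w\le\Lambda^{1/2}$, with probability at least $1-C/w$, we have $|\mathcal C_1|\ge\varepsilon V/w$, and every cluster has size either at least $\varepsilon V/w$ or at most $C\varepsilon^{-2}(\log\Lambda)^{5/2}$.*

**Theorem D.** *On the hypercube $\{0,1\}^m$, with $\lambda$ small and fixed, let $\varepsilon\to0$ and $\Lambda\to\infty$. With probability tending to one,*
$$c\,\varepsilon^{-2}\log(\varepsilon^3V)\le|\mathcal C_2|\le C\varepsilon^{-2}\log(\varepsilon^3V).$$

We do not claim that $2/5$ is optimal, and Theorem C does not assert uniqueness of the giant.

### Method

Define the capacity of a vertex set $A$ by
$$\operatorname{Cap}(A)=\sup\Big\{\frac{\|\mu\|_1^2}{\langle\mu,T\mu\rangle}:\ 0\ne\mu\ge0\text{ finitely supported in }A\Big\}.$$
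It is increasing in $A$, and $\operatorname{Cap}(A)\le|A|$. On infinite unimodular graphs our key inequality is
$$\mathbb E_\varepsilon\big[e^{c\varepsilon^2\operatorname{Cap}(K)};\,|K|<\infty\big]\le1.\tag{1}$$
It resembles the exact capacity law for level sets of the metric graph free field [DPR]. Its proof, in Section 3, combines the Duminil-Copin–Tassion argument [DT] in subgraphs with an exponential form of Hutchcroft's touching argument [H3], which is also used in [DERST]. Sections 4 and 5 show that large clusters have large capacity.

## 2. Preliminaries

On nonunimodular transitive graphs $p_c<p_{2\to2}$, and Theorem A is contained in [H1, Theorem 1.1]. We therefore assume that $G$ is unimodular, as finite graphs and $\mathbb Z^d$ are. We use the following known consequences of the triangle condition.

* **(I1)** $T^3(o,o)\le C$, $\ c\le\Omega p_c\le C$, and $p_c\le1-c$.
* **(I2)** $\chi_{-s}\le C/s$ for $0<s\le1$.
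* **(I3)** $\mathbb P_s(|K|\ge n)\le C(s+n^{-1/2})$ for $s\ge0$. Also $\mathbb P_0(|K|\ge n)\ge cn^{-1/2}$, provided $n\le cV^{2/3}$ if $G$ is finite.
* **(I4)** $d\chi_s/ds\ge c\chi_s^2$. This holds for all $s<0$ close to $0$ if $G$ is infinite, and at $s=0$ if $G$ is finite.

See [AN, BA, H2] for infinite graphs, and [BCHSS1, Theorems 1.1–1.3, Lemma 6.2, Proposition A.1] for finite graphs. For $n\ge\varepsilon^{-2}$, (I3) gives
$$\mathbb E_\varepsilon[|K|\wedge n]\le C\varepsilon n.\tag{2}$$
The tree-graph bounds $\mathbb E_s|K|^k\le(2k-3)!!\,\chi_s^{2k-1}$ of [AN], together with (I2), give
$$\mathbb E_{-\varepsilon}\big[|K|^2e^{c\varepsilon^2|K|}\big]\le C\varepsilon^{-3}.\tag{3}$$

A superscript $H$ denotes percolation on a subgraph $H$. We write $\partial A$ for the set of adjacent pairs $(a,v)$ with $a\in A$ and $v\notin A$. A *ghost set* $\mathcal G$ of intensity $h$ contains each vertex independently with probability $1-e^{-h}$.

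**Lemma 1 (change of measure).** *Let $E$ be an event determined by the vertex set $K(x)$ in a subgraph $H$, on which $|K(x)|\le n$. For $s,t\in[-\varepsilon,\varepsilon]$ there is $u\le4\varepsilon$ such that*
$$\mathbb P^H_s(E)^2\le e^{C\varepsilon^2n}\,\mathbb P^H_t(E)\,\mathbb P^H_u(E).$$

*Proof.* Put $Z=p_s^2/p_t+(1-p_s)^2/(1-p_t)$, so that $1\le Z\le1+C\varepsilon^2/\Omega$. Define $u$ by $p_u=p_s^2/(Zp_t)\le p_{4\varepsilon}$. Partition $E$ according to the states $\sigma$ of the at most $\Omega n$ edges touching $K(x)$. Each part satisfies $\mathbb P_s(\sigma)^2\le Z^{\Omega n}\mathbb P_t(\sigma)\mathbb P_u(\sigma)$. Apply Cauchy–Schwarz. ∎

Put $r=\lfloor1/\varepsilon\rfloor$. Let $B(x,k)$ be the ball of radius $k$ about $x$ in the open subgraph, and call its sphere of radius $j$ *level $j$*. Let $\Gamma(k)=\sup_{H,x}\mathbb P^H_\varepsilon(\text{level }k\ne\emptyset)$. The next lemma uses the argument of Kozma and Nachmias [KN1]; compare also [H1].

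**Lemma 2.** *For $1\le k\le r$ we have $\Gamma(k)\le C/k$. For $L\ge1$,*
$$\mathbb P_\varepsilon\big(\text{level }r\ne\emptyset,\ |B(o,r)|<r^2/L\big)\le C\varepsilon e^{-cL}.$$

*Proof.* Suppose breadth-first exploration finds $v$ vertices at level $j$. Then level $j+k$ is nonempty with conditional probability at most $v\Gamma(k)$.

If $|K(x)|\le\delta k^2$, some level in $(k,2k]$ has at most $\delta k$ vertices. Stopping at the first such level and using (I3) gives
$$\Gamma(3k)\le C\delta^{-1/2}/k+\delta k\,\Gamma(k)^2\qquad(k\le r,\ \delta\le1).$$
Take $C_1$ large and $\delta=C_1^{-4/3}$. Then $\Gamma(k)\le C_1/k$ implies $\Gamma(3k)\le C_1/(3k)$. Induction and monotonicity prove the first claim.

For the second claim we may assume that $L$ is large. We may also assume $L\le r$, since otherwise the event is empty. Call a nonempty level *thin* if it has at most $4r/L$ vertices. On the event, at least $r/4$ levels in $[r/2,r]$ are thin. Choose an integer $\ell\asymp r/L$ with $(4r/L)\Gamma(\ell)\le1/2$. Let $j_1$ be the first thin level $\ge r/2$, and let $j_{i+1}$ be the first thin level $\ge j_i+\ell$. The event forces $j_k$ to exist for $k=\lfloor r/(4\ell)\rfloor$. This has probability at most $\Gamma(\lceil r/2\rceil)2^{1-k}$. ∎

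The triangle condition also gives a Sobolev inequality.

**Lemma 3.** *For $s<0$,*
$$\|T_s\varphi\|_3\le C\|\varphi\|_{3/2},\qquad\|T_s^2\delta_x\|_3\le C,\qquad T_s^3(x,y)\le C.$$
*Also $\langle\varphi,T\varphi\rangle\le C\|\varphi\|_{3/2}^2$ for $\varphi\ge0$.*

*Proof.* The operator $T_s$ on $\ell^2$ has norm at most $\chi_s$. It is positive semidefinite, being the expectation of the sum of $1_A\otimes1_A$ over clusters $A$. Thus $T_s^3(x,y)\le T_s^3(o,o)\le C$.

Let $\varphi$ be finitely supported and let $D$ be multiplication by $|\varphi|^{1/4}$. The Cordes inequality says that $\|X^\theta Y^\theta\|\le\|XY\|^\theta$ for positive semidefinite $X,Y$ and $0<\theta\le1$. It gives
$$\|T_s^{1/2}D\|^6\le\|T_s^{3/2}D^3\|_{\rm HS}^2=\sum_x|\varphi(x)|^{3/2}T_s^3(x,x)\le C\|\varphi\|_{3/2}^{3/2}.$$
Applying $T_s^{1/2}D$ to $\operatorname{sgn}(\varphi)|\varphi|^{3/4}$ shows that $\|T_s^{1/2}\|_{3/2\to2}\le C$. By duality, $\|T_s^{1/2}\|_{2\to3}\le C$. These two bounds and $\|T_s^{3/2}\delta_x\|_2\le C$ give the first two claims. The last claim follows by monotone convergence as $s\uparrow0$. ∎

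## 3. The capacity inequality

Fix $b\in[-1/2,0]$ at which (I4) holds, with $b=0$ for finite $G$ and $b<0$ for infinite $G$. For finite $A$ define
$$\Phi(A)=p_c\sum_{(a,v)\in\partial A}\mathbb E_b^{G\setminus A}|K(v)|.$$
A different lower bound on this quantity appears in [H2].

**Lemma 4.** *There is $c_0>0$ such that $|A|+\Phi(A)\ge c_0\chi_b\operatorname{Cap}(A)$ for all finite $A$.*

*Proof.* Work under $\mathbb P_b$. Call a vertex $a$ *pivotal* for $(x,y)$ if $x\leftrightarrow y$ and every open path from $x$ to $y$ contains $a$. There are at least as many pivotal vertices as open pivotal edges. Mass transport, Russo's formula and (I4) therefore give, for every $a$,
$$\sum_{x,y}\mathbb P_b(a\text{ pivotal for }(x,y))=\sum_{a',y}\mathbb P_b(a'\text{ pivotal for }(o,y))\ge(1+b)\chi_b'\ge c\chi_b^2.$$
For infinite $G$, Russo's formula applies because $|K|$ has an exponential tail.

For $\mu\ge0$ supported in $A$, put $N_{xy}=\sum_a\mu(a)1(a\text{ pivotal for }(x,y))$. Two pivotal vertices lie, in some order, on one simple open path from $x$ to $y$. The BK inequality gives $\sum_{x,y}\mathbb E_bN_{xy}^2\le2\chi_b^2\langle\mu,T\mu\rangle$. By Cauchy–Schwarz,
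$$\sum_{x,y}\mathbb P_b(N_{xy}>0)\ge c\chi_b^2\,\|\mu\|_1^2/\langle\mu,T\mu\rangle.$$
If $N_{xy}>0$, a simple open path from $x$ to $y$ visits $A$. Split it at its first visit. By BK, the left side is at most $(|A|+\Phi(A))\chi_b$. ∎

**Lemma 5.** *For every induced subgraph $H$, vertex $v\in H$ and ghost intensity $h>0$,*
$$\mathbb P^H_{\varepsilon/2}(v\leftrightarrow\mathcal G)\ge\frac{\varepsilon\alpha}{4},\qquad\text{where }\alpha=\frac1{\chi_b}\mathbb E_b^H\big[|K(v)|(1-e^{-h|K(v)|})\big].$$

*Proof.* By exhaustion and monotone convergence we may take $H$ finite. In the monotone coupling, let $\mathcal S_s$ be the set of vertices of $H$ not connected to $\mathcal G$ in $H$ at parameter $p_s$. Put $m(s)=\mathbb P(v\notin\mathcal S_s)$. Given $\mathcal S_s$, the edges inside it are still independent with parameter $p_s$. As in [DT], Russo's formula gives, for $s\ge0$,
$$m'(s)\ge\mathbb E\Big[1(v\in\mathcal S_s)\,p_c\sum_{(x,y)\in\partial_H\mathcal S_s}T_b^{\mathcal S_s}(v,x)\Big].$$

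Write $\chi^{\mathcal S}=\mathbb E_b^{\mathcal S}|K(v)|$, with value $0$ if $v\notin\mathcal S$. For $v\in\mathcal S$, splitting a path at its first exit from $\mathcal S$ and using BK gives
$$\chi^H\le\chi^{\mathcal S}+\chi_b\,p_c\sum_{(x,y)\in\partial_H\mathcal S}T_b^{\mathcal S}(v,x).$$
Since $\mathcal S_s\subseteq\mathcal S_b$ and $\chi^H\le\chi_b$, we obtain
$$\chi_b\,m'(s)\ge(1-m(s))\chi^H-\mathbb E\chi^{\mathcal S_s}\ge\chi^H-\mathbb E\chi^{\mathcal S_b}-m(s)\chi_b.$$
Conditioning on $\mathcal S_b$ shows that $\mathbb E\chi^{\mathcal S_b}=\mathbb E_b^H[|K(v)|e^{-h|K(v)|}]$. Thus $m'\ge\alpha-m$, and $m(\varepsilon/2)\ge\alpha(1-e^{-\varepsilon/2})\ge\alpha\varepsilon/4$. ∎

**Proposition 6.** *For $0<h\le1$,*
$$\mathbb E_\varepsilon\Big[e^{-h|K|}\exp\Big\{\varepsilon^2\Big(c\operatorname{Cap}(K)-\frac{C|K|}{\chi_b\sqrt h}\Big)_+\Big\};\,|K|<\infty\Big]\le1.\tag{4}$$

*Proof.* Realise $\mathbb P_\varepsilon$ as $\omega\cup\zeta$. Here $\omega$ has law $\mathbb P_{\varepsilon/2}$, and $\zeta$ is an independent percolation with parameter $\delta\ge\varepsilon p_c/2$. Let $W$ be the set of vertices connected to $\mathcal G$ in $\omega$. If $o\notin W$, let $M$ be the $(\omega\cup\zeta)$-cluster of $o$ in $G\setminus W$, and let $N$ be the number of edges between $M$ and $W$.

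Consider the event $\mathcal E=\{|K|<\infty,\ K\cap\mathcal G=\emptyset\}$. It occurs exactly when $o\notin W$, $M$ is finite, and those $N$ edges are $\zeta$-closed. Conditioning on $\omega$, $\mathcal G$ and the restriction of $\zeta$ to $G\setminus W$ gives
$$\mathbb E[e^{\delta N};\mathcal E]\le\mathbb E[(1-\delta)^{-N};\mathcal E]=\mathbb P(o\notin W,\ |M|<\infty)\le1.\tag{5}$$

Now condition instead on $\{K=A,\ A\cap\mathcal G=\emptyset\}$, for a finite set $A$. The edges and ghost marks of $G\setminus A$ are unconditioned. On this event $M=A$, and $W$ is the set of vertices $\omega$-connected to $\mathcal G$ in $G\setminus A$. So the conditional mean of $\delta N$ is
$$\delta\sum_{(a,v)\in\partial A}\mathbb P_{\varepsilon/2}^{G\setminus A}(v\leftrightarrow\mathcal G).$$
By (I3), $\mathbb E_b^{G\setminus A}[|K(v)|e^{-h|K(v)|}]\le\mathbb E_0[|K|\wedge h^{-1}]\le Ch^{-1/2}$. Lemmas 5 and 4 now show that the conditional mean is at least
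$$\frac{\varepsilon^2}{8\chi_b}\big(\Phi(A)-C|A|h^{-1/2}\big)\ge\varepsilon^2\Big(c\operatorname{Cap}(A)-\frac{C|A|}{\chi_b\sqrt h}\Big).$$
It is also nonnegative. The conditional Jensen inequality in (5) gives (4). ∎

For infinite $G$, let $b\uparrow0$, so that $\chi_b\to\infty$, and then let $h\downarrow0$. Fatou's lemma gives (1).

Call $K$ **small** if $|K|<\infty$ when $G$ is infinite, and if $|K|\le\varepsilon^{-2}\Lambda^{2/3}$ when $G$ is finite and $\Lambda\ge1$.

**Corollary 7.** *For $u\ge1$, $\ \mathbb P_\varepsilon(K\text{ small},\ \operatorname{Cap}(K)\ge u\varepsilon^{-2})\le C\varepsilon e^{-cu}$.*

*Proof.* For bounded $u$, use $\operatorname{Cap}(K)\le|K|$ and (I3). So assume that $u$ is large.

If $G$ is infinite, (1) gives
$$\mathbb E_\varepsilon\big[e^{c\varepsilon^2\operatorname{Cap}(K)}-1;\,|K|<\infty\big]\le\mathbb P_\varepsilon(|K|=\infty)\le C\varepsilon,$$
and Markov's inequality applies.

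If $G$ is finite, take $h=\varepsilon^2\Lambda^{-2/3}$ and subtract $\mathbb E_\varepsilon e^{-h|K|}$ from both sides of (4). By (2), the right side becomes at most $C\varepsilon$. For small $K$ we have $h|K|\le1$ and $\varepsilon^2|K|/(\chi_0\sqrt h)\le1/\lambda$. Markov's inequality applies again. ∎

## 4. From volume to capacity, and Theorem A

**Proposition 8.** *Let $n\ge\varepsilon^{-2}$ and $L=(\varepsilon^2n)^{2/5}$. Then*
$$\mathbb P_\varepsilon\big(n\le|K|<\infty,\ \operatorname{Cap}(K)<cL\varepsilon^{-2}\big)\le C\varepsilon e^{-cL}.$$

*Proof.* Put $S=(p_\varepsilon/p_{-\varepsilon})^r\,T_{-\varepsilon}$. The prefactor lies in $[1,C]$. So $S$ satisfies the bounds of Lemma 3 and has row sums $\sigma\le C/\varepsilon$. Thinning the open edges shows that
$$\mathbb P_\varepsilon(y\in B(x,r))\le S(x,y).$$
Call $x$ *fat* if $|B(x,r)|\ge r^2/L$, and put $U(x)=\sum_{y\text{ fat}}S(x,y)$. We first show that $U$ is rarely much larger than $L$.

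*Step 1: a tree-graph bound.* Take a ghost set of intensity $h=L/r^2$, and let $\mathcal L=\bigcup_{y\in\mathcal G}B(y,r)$. Let $g=tS\delta_o$, where $t>0$ is a small constant, and write $g(\mathcal L)=\sum_{x\in\mathcal L}g(x)$. Let $F,F_o$ be the minimal nonnegative solutions of
$$F=S(g+F^2/2),\qquad F_o=S(\delta_o+FF_o).$$
We claim that
$$\mathbb E_\varepsilon\big[1(o\in\mathcal L)e^{g(\mathcal L)}\big]\le h\|F_o\|_1\,e^{h\|F\|_1}.\tag{6}$$

Suppose $x_0=o,x_1,\dots,x_k\in\mathcal L$. Let each vertex of $\mathcal L\setminus\mathcal G$ point along an open edge to a neighbour that is closer to $\mathcal G$ in the open subgraph. Following pointers from the $x_i$ produces disjoint open trees of depth at most $r$, rooted at distinct ghost vertices.

Split each tree successively at its branch points. This represents it as a planted binary tree whose leaves are labelled by the indices of its $x_i$. The edges of the binary trees correspond to edge-disjoint open paths of length between $0$ and $r$. By BK, $\mathbb P(x_0,\dots,x_k\in\mathcal L)$ is at most the sum over such forests and their vertex positions, with weight $h$ per root and $S$ per edge.

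Multiply by $\prod_{i=1}^kg(x_i)/k!$ and sum over $k$ and $x_1,\dots,x_k$. Decomposing at the first branch point shows that trees rooted at $y$ have exponential generating function $F(y)$ if they omit the label $0$, and $F_o(y)$ if they contain it. The exponential formula gives (6).

*Step 2: estimating the generating functions.* The iterates $F_0=0$, $F_{j+1}=S(g+F_j^2/2)$ increase to $F$. Lemma 3 gives $\|F_{j+1}\|_3\le Ct+C\|F_j\|_3^2$. Hence $\|F\|_3\le2Ct$ for small $t$. By Hölder's inequality, for small $t$,
$$SF(x)\le tS^3(x,o)+\tfrac12\|S^2\delta_x\|_3\|F\|_3^2\le\tfrac12.$$
Consequently $\|F\cdot S\psi\|_1=\langle SF,\psi\rangle\le\frac12\|\psi\|_1$ for all $\psi\ge0$.

Take $\psi_j=g+F_j^2/2$. Since $F_{j+1}^2\le F\cdot S\psi_j$, we get $\|\psi_{j+1}\|_1\le\|g\|_1+\frac14\|\psi_j\|_1$. So $\|F\|_1\le2\sigma\|g\|_1=2t\sigma^2$. Iterating the equation for $F_o$ in the same way gives $\|F_o\|_1\le2\sigma$. The right side of (6) is therefore at most $CL\varepsilon e^{CL}$.

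Given the edges, each fat vertex lies in $\mathcal L$ with probability at least $1/2$. Apply the Harris and Jensen inequalities to the ghost set. They show that the left side of (6) is at least $\frac12\mathbb E_\varepsilon[1(o\text{ fat})e^{tU(o)/2}]$. Thus, for a large constant $C_2$,
$$\mathbb P_\varepsilon(o\text{ fat},\ U(o)>C_2L)\le C\varepsilon e^{-L}.$$

Call $x$ *good* if it is fat and $U(x)\le C_2L$. If $|K|\ge n$ and $o$ is not fat, then level $r$ is nonempty. Lemma 2 therefore gives
$$\mathbb P_\varepsilon(|K|\ge n,\ o\text{ not good})\le C\varepsilon e^{-cL}.$$
By mass transport, the probability that $n\le|K|<\infty$ and at least half of $K$ is not good is at most twice this.

*Step 3: the energy.* Suppose $K$ has at least $n/2$ good vertices, and let $\mu$ be the indicator of $\lceil n/2\rceil$ of them. Write $T_-=T_{-\varepsilon}$. Then
$$\langle\mu,T_-\mu\rangle\le CLn,\qquad\|T_-\mu\|_2^2\le\chi_{-\varepsilon}\langle\mu,T_-\mu\rangle\le CLn/\varepsilon.$$

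Let $\mathsf A$ be the adjacency matrix, and put $\kappa=(p_c-p_{-\varepsilon})/(1-p_{-\varepsilon})\le C\varepsilon/\Omega$. Condition on the $p_{-\varepsilon}$-cluster of $x$, and split a $p_c$-open path at its last exit from that cluster. This gives $T\le T_-+\kappa T_-\mathsf AT$ entrywise. Substituting the transposed inequality gives
$$T\le T_-+\kappa T_-\mathsf AT_-+\kappa^2T_-\mathsf AT\mathsf AT_-.$$

The first two terms contribute at most $CLn$ to $\langle\mu,T\mu\rangle$. The third contributes $\langle\varphi,T\varphi\rangle$, where $\varphi=\kappa\mathsf AT_-\mu$. We have $\|\varphi\|_1\le Cn$ and $\|\varphi\|_2^2\le C\varepsilon Ln$. By Lemma 3 and interpolation,
$$\langle\varphi,T\varphi\rangle\le C\|\varphi\|_1^{2/3}\|\varphi\|_2^{4/3}\le Cn(\varepsilon^2n)^{1/3}L^{2/3}=CnL^{3/2}.$$
Hence $\operatorname{Cap}(K)\ge cnL^{-3/2}=cL\varepsilon^{-2}$. ∎

Combine Proposition 8 with Corollary 7, using (I3) when $\varepsilon^2n$ is bounded. For both finite and infinite $G$ we obtain
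$$\mathbb P_\varepsilon(K\text{ small},\ |K|\ge n)\le C\varepsilon e^{-c(\varepsilon^2n)^{2/5}}\qquad(n\ge\varepsilon^{-2}).\tag{7}$$

**Proof of Theorem A.** For $n\le\varepsilon^{-2}$ the upper bound is (I3). For larger $n$ it is (7), after decreasing $c$ to replace $\varepsilon$ by $n^{-1/2}$.

For the lower bound, let $E=\{n\le|K|\le C_3n\}$. For a large constant $C_3$, (I3) gives $\mathbb P_0(E)\ge cn^{-1/2}$. It also gives $\mathbb P_u(E)\le Cn^{-1/2}e^{\varepsilon^2n}$ for $u\le4\varepsilon$. Lemma 1 with $s=0$ and $t=\varepsilon$ yields
$$\mathbb P_\varepsilon(n\le|K|\le C_3n)\ge cn^{-1/2}e^{-C\varepsilon^2n}.\tag{8}$$
The moment estimates follow by summation. ∎

The same proof gives (8) on finite $G$ for $n\le cV^{2/3}$.

## 5. Linear capacity

Under an additional estimate on $T$, the capacity is proportional to the volume.

**Proposition 9.** *There is a constant $\eta>0$ with the following property. Let $n\ge\varepsilon^{-2}$ and $L_0\ge1$. Suppose that for every set $U$ with $|U|\le n$,*
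$$\sup_x\sum_zT_{-\varepsilon}(x,z)\,1\big(T1_U(z)>L_0\big)\le\eta/\varepsilon.\tag{9}$$
*Then, with constants that may also depend on $L_0$, for every subgraph $H$ and vertex $x$,*
$$\mathbb P_\varepsilon^H\big(|K(x)|\ge n,\ \operatorname{Cap}(K(x))<cn\big)\le C\varepsilon e^{-c\varepsilon^2n}.$$

*Proof.* Write the configuration as $\omega\cup\zeta$. Here $\omega$ has parameter $p_{-\varepsilon}$, and $\zeta$ is independent with parameter $\kappa\le C\varepsilon/\Omega$. Explore $\omega$-clusters $D_1,D_2,\dots$, starting with that of $x$, as follows.

After finding $D_j$, stop if the total volume is at least $n$. Otherwise reveal $\zeta$ on the edges touching $D_j$. If some revealed $\zeta$-open edge leaves $D_1\cup\dots\cup D_j$, let $D_{j+1}$ be the $\omega$-cluster of its outer endpoint. If there is no such edge, stop: all of $K(x)$ has been found.

Given the past, each $D_j$ is a $p_{-\varepsilon}$-cluster in a subgraph. Let $J$ be the number of pieces. At most $\Omega(|K(x)|\wedge n)$ edges of $\zeta$ are queried, and at least $J-1$ of them are open. Wald's identity with (2), and a binomial Chernoff bound, give
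$$\mathbb EJ\le C\varepsilon^2n,\qquad\mathbb P(J>J_0)\le e^{-\varepsilon n}\le C\varepsilon e^{-\varepsilon^2n},$$
where $J_0=\lceil C_4\varepsilon n\rceil$ and $C_4$ is a large constant.

We retain subsets $U_j\subseteq D_j$ recursively. Put $U_{<j}=\bigcup_{i<j}U_i$, and retain $a\in D_j$ if
$$T1_{D_j}(a)\le L\qquad\text{and}\qquad T1_{U_{<j}}(a)\le L.$$
Here $L\ge L_0$ is a constant. The union $U$ of the retained sets satisfies $\langle1_U,T1_U\rangle\le3L|U|$.

Let $X_j=|D_j\setminus U_j|$, with $X_j=0$ for $j>J$. The tree-graph inequality bounds the conditional mean of $\langle1_{D_j},T1_{D_j}\rangle$ by $\chi_{-\varepsilon}T^3(o,o)\le C/\varepsilon$. Together with (9), this gives $\mathbb E[X_j\mid\text{past}]\le2\eta/\varepsilon$ if $L\ge C/\eta$. Use $e^y\le1+y+y^2e^y$ and (3). For small $\eta$,
$$\mathbb E[e^{\eta\varepsilon^2X_j}\mid\text{past}]\le1+\beta\,1(J\ge j),\qquad\beta=C\eta^2\varepsilon,$$
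where $C$ does not depend on $\eta$.

Thus $z_j=\mathbb E\exp(\eta\varepsilon^2\sum_{i\le j}X_i)-1$ satisfies $z_j\le(1+\beta)z_{j-1}+\beta\,\mathbb P(J\ge j)$. Fix $\eta$ so small that $\beta J_0\le\eta\varepsilon^2n/4$. Then
$$\mathbb P\Big(\sum_{j\le J_0}X_j\ge n/2\Big)\le\frac{\beta e^{\beta J_0}\,\mathbb EJ}{e^{\eta\varepsilon^2n/2}-1}\le C\varepsilon e^{-c\varepsilon^2n}.$$
Outside this event and $\{J>J_0\}$, the condition $|K(x)|\ge n$ implies $|U|\ge n/2$. Hence $\operatorname{Cap}(K(x))\ge n/(6L)$. ∎

## 6. Proof of Theorem B

Put $\xi=\varepsilon^{-1/2}$. The bound on $T$ gives $\|T1_Z\|_\infty\le C|Z|^{2/d}$ for finite $Z$. In particular,
$$\operatorname{Cap}(Z)\ge c|Z|^{(d-2)/d}.\tag{10}$$

**The volume.** Let $|U|\le n$ and let $Z=\{T1_U>1\}$, which is a finite set. Then $|Z|\le\langle1_U,T1_Z\rangle\le Cn|Z|^{2/d}$. So $\|T1_Z\|_\infty\le Cn^{2/(d-2)}$, and (9) holds with $L_0=1$ for $n\le c\xi^{d-2}$.

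Proposition 9 and Corollary 7 give the volume statement in this range. Monotonicity in $n$ extends it to $n\le\xi^{d-2}$, with different constants.

**The radius.** We use [HMS, Theorem 1.2], also proved in [CHS]: for $0\le s\le1/2$,
$$cR^{-2}e^{-C\sqrt sR}\le\mathbb P_{-s}(\operatorname{Rad}\ge R)\le CR^{-2}e^{-c\sqrt sR}.\tag{11}$$
Let $k=\lceil(R\wedge\xi)^2/8\rceil$. If $\operatorname{Rad}\ge R$, either level $k$ is nonempty or an open path of length less than $k$ reaches distance $R$. Lemma 2 at $4\varepsilon$ and thinning give
$$\mathbb P_{4\varepsilon}(\operatorname{Rad}\ge R)\le C/k+(1+4\varepsilon)^k\,\mathbb P_0(\operatorname{Rad}\ge R)\le C(R\wedge\xi)^{-2}.\tag{12}$$

*Lower bound.* Let $n=C_5(R\wedge\xi)^4\max(1,R/\xi)$ and $E=\{\operatorname{Rad}\ge R,\ |K|\le n\}$. Bound $\mathbb P_{-\varepsilon}(|K|>n)$ by (I3) if $R\le\xi$, and by (3) otherwise. For large $C_5$, (11) then gives $\mathbb P_{-\varepsilon}(E)\ge cR^{-2}e^{-CR/\xi}$. Lemma 1 with $s=-\varepsilon$ and $t=\varepsilon$, together with (12), gives a bound of the same form for $\mathbb P_\varepsilon(E)$.

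*Upper bound for $R\le100\xi^{3/2}$.* Bounded $R/\xi$ is covered by (12). Let $\operatorname{Rad}_x$ be the radius of $K(x)$ about $x$. We claim that there is $c_1\in(0,1)$ such that, for $\xi\le R\le100\xi^{3/2}$ and all $H,x$,
$$\mathbb P_\varepsilon^H\big(\operatorname{Rad}_x\ge R,\ \operatorname{Cap}(K(x))<c_1\xi^3R\big)\le C\varepsilon e^{-cR/\xi}.\tag{13}$$

Take $n=\delta\xi^3R$, where $\delta$ is a small constant. If $n<\varepsilon^{-2}$, then $R/\xi$ is bounded and (12) suffices. Otherwise Lemma 1, (11) and (12) give
$$\mathbb P_\varepsilon^H(\operatorname{Rad}_x\ge R,\ |K(x)|\le n)^2\le C\varepsilon^2e^{(C\delta-c)R/\xi}.$$
Since $n\le100\xi^{9/2}\le c\xi^{d-2}$ for small $\varepsilon$, Proposition 9 handles the case $|K(x)|\ge n$. This proves (13). Corollary 7 now bounds $\mathbb P_\varepsilon(R\le\operatorname{Rad}<\infty)$ by $C\varepsilon e^{-cR/\xi}\le CR^{-2}e^{-cR/(2\xi)}$.

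*Upper bound for $R>100\xi^{3/2}$.* Put
$$\ell=\xi^{3/2},\qquad a=c_1\xi^3\ell,\qquad N=\lfloor R/(10\ell)\rfloor-1.$$
Let $K_j$ be the cluster of the origin inside the box $Q_j=[-10j\ell,10j\ell]^d$. Let $\mathcal F_j$ reveal $K_j$ and the edges of $Q_j$ touching it. Let $Y_j$ be the set of vertices of $K_j$ with a neighbour outside $Q_j$. Finally, let $H_j$ consist of the unrevealed edges inside the annulus
$$A_j=\{x:(10j-3)\ell\le\|x\|_\infty\le(10j+3)\ell\}.$$

Let $E_j$ be the event that $|Y_j|\le a^2$ and some $x\in Y_j$ has an $H_j$-cluster of radius at least $\ell$ and capacity less than $a$. Then $E_j\in\mathcal F_{j+1}$. By (13), for small $\varepsilon$,
$$\mathbb P_\varepsilon(E_j\mid\mathcal F_j)\le Ca^2e^{-c\sqrt\xi}\le e^{-c'\sqrt\xi}.$$
The probability that at least half of $E_1,\dots,E_N$ occur is therefore at most $2^Ne^{-c'N\sqrt\xi/2}\le e^{-cR/\xi}$.

Suppose that $\operatorname{Rad}\ge R$ and that $E_j$ fails, where $j\le N$. We claim that $\operatorname{Cap}(K\cap A_j)\ge a$. If $|Y_j|>a^2$, this follows from (10). Otherwise take a simple open path from the origin to distance $R$, and let $x$ be its last vertex in $K_j$. The next edge leaves $Q_j$, so $x\in Y_j$ and the rest of the path is unrevealed. Hence the $H_j$-cluster of $x$ has radius at least $\ell$. As $E_j$ fails, its capacity is at least $a$.

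For each such $j$, choose a probability measure $\mu_j$ on $K\cap A_j$ with $\langle\mu_j,T\mu_j\rangle\le1/a$. Since $\ell^{d-2}\ge a$, for $i\ne j$ we have
$$\langle\mu_i,T\mu_j\rangle\le C(\ell|i-j|)^{2-d}\le C|i-j|^{2-d}/a.$$
If there are at least $N/2$ such indices, testing with $\sum_j\mu_j$ gives $\operatorname{Cap}(K)\ge cNa\ge c\varepsilon^{-2}R/\xi$. Corollary 7 yields $\mathbb P_\varepsilon(R\le\operatorname{Rad}<\infty)\le Ce^{-cR/\xi}$. Since $R/\xi\ge R^{1/3}$, decreasing $c$ supplies the factor $R^{-2}$. ∎

## 7. Proof of Theorem C

Let $G$ be finite and put $\chi=\chi_0=\lambda V^{1/3}$. Use the monotone coupling by independent uniform edge labels, and let $K_s$ be the cluster of $o$ at time $s\ge0$.

Given the history of $K_s$, its boundary labels are independent and uniform on $(p_s,1]$. The labels of edges not touching it are unconditioned. Thus $K_s$ is a Markov jump process. From state $B$, each $(a,v)\in\partial B$ opens at rate $p_c/(1-p_s)$ and adds a $p_s$-cluster of $v$ in $G\setminus B$.

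**Lemma 10 (linear growth).** *Let $y=c_0\chi\operatorname{Cap}(A)$. For $s,t\ge0$ with $s+t\le\varepsilon_0$,*
$$\mathbb P\big(|K_{s+t}|\le yt/8\mid K_s=A\big)\le e^{-yt/(8\chi^2)}.$$

*Proof.* The tree-graph inequality gives $\mathbb E_0^H|K(v)|^2\le\chi^2\,\mathbb E_0^H|K(v)|$. Therefore
$$\mathbb E_0^H\big[1-e^{-|K(v)|/\chi^2}\big]\ge\mathbb E_0^H|K(v)|/(2\chi^2).$$
Let $f(B)=e^{-|B|/\chi^2}1(|B|\le y/2)$. If $B\supseteq A$ and $|B|\le y/2$, Lemma 4 gives $\Phi(B)\ge y/2$. So for all $B\supseteq A$, the generator applied to $f$ is at most
$$-f(B)\Phi(B)/(2\chi^2)\le-f(B)\,y/(4\chi^2).$$
Hence $\mathbb E[f(K_{s+t})\mid K_s=A]\le e^{-yt/(4\chi^2)}$. Apply Markov's inequality. ∎

We trace large clusters back to the edge of the critical window, using a gap argument in the spirit of Bollobás [Bo]. Let $C_6$ be a large constant and $c_2$ a small one. Put
$$\varepsilon_j=2^{-j}\varepsilon,\qquad\Lambda_j=2^{-j}\Lambda,\qquad n_j=\varepsilon_j^{-2}(C_6\log\Lambda_j)^{5/2}.$$
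Choose $J$ with $c_2w\le\Lambda_J^2<4c_2w$. The probability bound in Theorem C is trivial for bounded $w$. So we may assume that $J\ge1$ and that $\Lambda_J$ is large.

*Step 1: gaps.* For $j<J$, let $\mathcal B_j$ be the event that at some time in $[\varepsilon_{j+1},\varepsilon_j]$ some cluster has size in $[n_j,4n_j]$. For large $C_6$, (7) gives
$$\mathbb P(n_j\le|K_s|\le8n_j)\le C\varepsilon_j\Lambda_j^{-5}\qquad(\varepsilon_j/2\le s\le2\varepsilon_j).\tag{14}$$

Let $\tau$ be the first time in $[\varepsilon_{j+1},\varepsilon_j]$ at which $|K_\tau|\in[n_j,4n_j]$, with $\tau=\infty$ if there is none. In a further time $t\le\varepsilon_j$, the expected number of boundary edges of $K_\tau$ that open is at most $Ctn_j$. All new vertices lie in the clusters, in $G\setminus K_\tau$, of the outer endpoints of these edges.

By (2) and Markov's inequality for the truncated growth, more than $4n_j$ vertices are added with probability at most $Ct\varepsilon_jn_j$. This is at most $1/2$ for $t=c/(\varepsilon_jn_j)$. Integrating (14) over $s$ gives
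$$\tfrac t2\,\mathbb P(\tau<\infty)\le C\varepsilon_j^2\Lambda_j^{-5}.$$
On $\mathcal B_j$, at least $n_j$ choices of root have $\tau<\infty$. Thus
$$\mathbb P(\mathcal B_j)\le(V/n_j)\,\mathbb P(\tau<\infty)\le C\Lambda_j^{-2},\qquad\sum_{j<J}\mathbb P(\mathcal B_j)\le C/w.$$

Edges open one at a time, and merging two clusters of size less than $n_j$ gives size less than $2n_j$. So, outside $\mathcal B_j$, every cluster of size at least $n_j$ at time $\varepsilon_j$ contains a cluster of size more than $4n_j\ge n_{j+1}$ at time $\varepsilon_{j+1}$.

Call a cluster of size at least $n_J$ at time $\varepsilon_J$ a *seed*. If no $\mathcal B_j$ occurs, every cluster of size at least $n_0$ at time $\varepsilon$ contains a seed.

*Step 2: all seeds grow.* By Proposition 8, the expected number of seeds with capacity less than $c\varepsilon_J^{-2}$ is at most $(V/n_J)\,C\varepsilon_J\Lambda_J^{-5}\le C/w$.

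For any other seed, the quantity $y$ of Lemma 10 is at least $cV/\Lambda_J^2$. This is at least $16V/w$ if $c_2$ is small. Apply that lemma with $t=\varepsilon-\varepsilon_J\ge\varepsilon/2$. The expected number of these seeds that fail to reach size $\varepsilon V/w$ by time $\varepsilon$ is at most
$$(V/n_J)\,\mathbb P(|K_{\varepsilon_J}|\ge n_J)\,e^{-c\Lambda/w}\le C\Lambda_J^3e^{-cw}\le C/w.$$
This proves the dichotomy of cluster sizes.

*Step 3: existence.* By [BCHSS1, Theorem 1.3], $\mathbb P_0(|\mathcal C_1|\ge V^{2/3}/w)\ge1-C/w$. For large $\Lambda$ we have $n_0\le V^{2/3}/w$. Monotonicity and the dichotomy give $|\mathcal C_1|\ge\varepsilon V/w$ with probability at least $1-C/w$.

Taking $w$ to be a large constant gives $\mathbb E_\varepsilon|\mathcal C_1|\ge c\varepsilon V$ for large $\Lambda$. For bounded $\Lambda$ this follows from $\mathbb E_0|\mathcal C_1|\ge cV^{2/3}$. Finally, $\chi_\varepsilon\ge\mathbb E_\varepsilon[|\mathcal C_1|^2]/V\ge c\varepsilon^2V$. The matching upper bounds are [BCHSS1, Theorem 1.4]. ∎

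## 8. Proof of Theorem D

We use two facts about the hypercube from [HN].

1. With high probability, $|\mathcal C_1|=(2+o(1))\varepsilon V$ and $|\mathcal C_2|=o(\varepsilon V)$ (their Theorem 1.1).
2. There is $m_0=O(m\log m)$ such that $(p_c(m-1))^{m_0}=O(1)$ and all $m_0$-step transition probabilities of non-backtracking walk are $O(1/V)$. These are among the conditions of their Theorem 1.3, which they verify for the hypercube.

**Upper bound.** Let $\mathsf P$ be the simple random walk matrix, and put $\mathsf R=\sum_{j<m_0}(mp_c)^j\mathsf P^j$. By fact 2, the row sums of $\mathsf R$ are at most $m^D$ for some fixed integer $D$. Split each long simple path after $m_0$ steps and use BK. This gives
$$T_s(x,y)\le\mathsf R(x,y)+C\chi_s/V\qquad(s\le0).$$

We verify (9) for large $m$ and $n\le\min(V^{2/3},m^2\varepsilon^{-2})$. If $|U|\le n$, then $T1_U\le\mathsf R1_U+C$. There are two cases.

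* Suppose $n\le m^{2D+4}$, and put $k=3D+4$. For $j\ge2k$, every entry of $\mathsf P^j$ is at most $\mathsf P^{2k}(o,o)\le(2k/m)^k$. The terms with $j<2k$ have bounded row sums. So $\mathsf R1_U\le C$, and the sum in (9) vanishes for a large constant $L_0$.
* Suppose $n>m^{2D+4}$, so that $1/\varepsilon>m^{D+1}$. The set $Z=\{\mathsf R1_U>1\}$ has at most $m^Dn$ elements. Hence $T_{-\varepsilon}1_Z\le m^D+C\varepsilon^{-1}m^DV^{-1/3}=o(1/\varepsilon)$, which gives (9).

In this range of $n$, Proposition 9 can replace Proposition 8, and (7) holds with exponent $1$. The proof of Theorem C therefore applies with $n_j=C_6\varepsilon_j^{-2}\log\Lambda_j$. These values lie in the required range at all times used in that proof.

So for fixed $w$, with probability at least $1-C/w$, every cluster of size at least $n_0$ has size at least $\varepsilon V/w$. By fact 1, $\limsup\mathbb P_\varepsilon(|\mathcal C_2|\ge n_0)\le C/w$. Now let $w\to\infty$.

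**Lower bound.** Let $n=\delta\varepsilon^{-2}\log\Lambda$ with $\delta$ a small constant, and let $n'=2C_3n$. Put
$$f(k)=1(k\ge n)(1-k/n')_+,\qquad Z=\sum_xf(|K(x)|).$$
By (8), $\mathbb E_\varepsilon Z\ge cVn^{-1/2}e^{-C\varepsilon^2n}$. For $k\le k'$ we have
$$f(k)-f(k')\le1(n\le k\le n')\,\frac{(k'-k)\wedge n'}{n'}.$$

Fix a set $B$ with $|B|\le n'$, and let $K'(y)$ be the cluster of $y$ in $G\setminus B$. The set $K(y)\setminus K'(y)$ is covered by the clusters, in $G\setminus K'(y)$, of the vertices of $B$ joined to $K'(y)$ by an open edge. Condition on $K'(y)$, use (2), and sum over $y$. With (I3), this gives
$$\sum_{y\notin B}\mathbb E_\varepsilon\big[f(|K'(y)|)-f(|K(y)|)\big]\le C\varepsilon\,p_\varepsilon\sum_{(a,v)\in\partial B}\mathbb E_\varepsilon\big[|K'(v)|;\,n\le|K'(v)|\le n'\big]\le C\varepsilon^2n^2.$$

Conditioning on $K(x)=B$ now gives $\mathbb E_\varepsilon Z^2\le\mathbb E_\varepsilon Z\,(n'+\mathbb E_\varepsilon Z+C\varepsilon^2n^2)$. Hence, for small $\delta$,
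$$\frac{\operatorname{Var}Z}{(\mathbb E_\varepsilon Z)^2}\le C(\log\Lambda)^{5/2}\Lambda^{C\delta-3}\longrightarrow0.$$
With high probability some cluster has size in $[n,n']$. Since $n'=o(\varepsilon V)$, fact 1 shows that this cluster is not $\mathcal C_1$. ∎

## References

* [AN] M. Aizenman, C. Newman, Tree graph inequalities and critical behavior in percolation models, *J. Stat. Phys.* (1984).
* [BA] D. Barsky, M. Aizenman, Percolation critical exponents under the triangle condition, *Ann. Probab.* (1991).
* [BCHSS1] C. Borgs, J. Chayes, R. van der Hofstad, G. Slade, J. Spencer, Random subgraphs of finite graphs: I, arXiv:math/0401069.
* [BCHSS2] The same authors, Random subgraphs of finite graphs: II, arXiv:math/0401070.
* [Bo] B. Bollobás, The evolution of random graphs, *Trans. AMS* (1984).
* [CHS] S. Chatterjee, J. Hanson, P. Sosoe, Subcritical connectivity and some exact tail exponents in high dimensional percolation, *Comm. Math. Phys.* (2023).
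* [DERST] S. Diskin, P. Easo, R. Ramanan Radhakrishnan, B. Sudakov, V. Tassion, Supercritical sharpness of percolation, arXiv:2603.03257.
* [DPR] A. Drewitz, A. Prévost, P.-F. Rodriguez, Cluster capacity functionals and isomorphism theorems for Gaussian free fields, *Probab. Theory Related Fields* (2022).
* [DT] H. Duminil-Copin, V. Tassion, A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model, *Comm. Math. Phys.* (2016).
* [FH] R. Fitzner, R. van der Hofstad, Mean-field behavior for nearest-neighbor percolation in $d>10$, *Electron. J. Probab.* (2017).
* [GHL] C. Gu, T. Hutchcroft, X. Li, Diffusivity and metric exponents for slightly supercritical percolation in high dimensions, arXiv:2611.30115.
* [GM] G. Grimmett, J. Marstrand, The supercritical phase of percolation is well behaved, *Proc. Roy. Soc. A* (1990).
* [H1] T. Hutchcroft, Slightly supercritical percolation on nonamenable graphs I, arXiv:2002.02916.
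* [H2] T. Hutchcroft, On the derivation of mean-field percolation critical exponents from the triangle condition, arXiv:2106.06400.
* [H3] T. Hutchcroft, Transience and anchored isoperimetric dimension of supercritical percolation clusters, *Electron. J. Probab.* (2023).
* [Ha] T. Hara, Decay of correlations in nearest-neighbor self-avoiding walk, percolation, lattice trees and animals, *Ann. Probab.* (2008).
* [HHS] T. Hara, R. van der Hofstad, G. Slade, Critical two-point functions and the lace expansion for spread-out high-dimensional percolation and related models, *Ann. Probab.* (2003).
* [HMS] T. Hutchcroft, E. Michta, G. Slade, High-dimensional near-critical percolation and the torus plateau, arXiv:2107.12971.
* [HN] R. van der Hofstad, A. Nachmias, Hypercube percolation, arXiv:1201.3953.
* [KN1] G. Kozma, A. Nachmias, The Alexander–Orbach conjecture holds in high dimensions, *Invent. Math.* (2009).
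* [KN2] G. Kozma, A. Nachmias, Arm exponents in high dimensional percolation, *J. Amer. Math. Soc.* (2011).
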